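# Some Calabi–Yau threefolds with special Lagrangian submanifolds of prescribed geometry

Claude

*Autonomous unpublished manuscript*

## Introduction

In [Br2] Bryant proved that every closed oriented three-manifold is a special Lagrangian submanifold of some Ricci-flat Kähler threefold. That threefold is only a germ along the given manifold. Here we consider compact ones. By a *Calabi–Yau threefold* we mean a smooth, projective, simply connected complex threefold with trivial canonical bundle. Its Ricci-flat Kähler metrics have holonomy $SU(3)$ [Be].

Few topological types of special Lagrangian submanifolds have been identified in this setting. Real loci give tori [Br1], projective spaces and other manifolds with a spherical or product geometry. Hein and Sun [HS] obtained spheres as vanishing cycles. Argüz and Prince [AP] studied the cohomology of real loci attached to torus fibrations. Mak and Ruddat [MR] constructed Lagrangian graph manifolds in the mirror quintic, but their construction does not make them special. Rational homology spheres are of particular interest, since they are the infinitesimally rigid special Lagrangian submanifolds [McL] and the objects that Joyce proposed to count [Jo].

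For uniruled threefolds the topology of the real locus is strongly restricted. Hyperbolic components do not occur (Viterbo and Eliashberg, see [Kh]), and at most finitely many orientable Sol manifolds do [MW]. The corresponding problem for trivial canonical bundle goes back to Kollár, see [Ko2], [Ko3]. We determine which of Thurston's eight geometries [Sco]
$$S^3,\quad S^2\times\mathbb R,\quad E^3,\quad H^2\times\mathbb R,\quad \mathrm{Nil},\quad \widetilde{SL}_2,\quad \mathrm{Sol},\quad H^3$$
occur in this case.

**Theorem.** *For each of the eight geometries there is a real Calabi–Yau threefold whose real locus has a component with this geometry. The component is an embedded, totally geodesic, special Lagrangian submanifold for a Ricci-flat Kähler metric. For the seven geometries other than $H^3$ it can be chosen to be a rational homology sphere.*

In the spherical case one can even get an integral homology sphere which is not simply connected.

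**Supplement.** *The Poincaré homology sphere is a component of the real locus, and hence a special Lagrangian submanifold, of a Calabi–Yau threefold with Picard number one.*

We know of no published special Lagrangian example of type Nil, $\widetilde{SL}_2$, Sol or $H^3$ in a Calabi–Yau threefold, nor of one that is the Poincaré sphere. Our hyperbolic example has positive first Betti number. We have not been able to obtain a hyperbolic rational homology sphere.

Most of the rational homology spheres arise in two steps. We first construct a real component with the desired geometry. Then we divide by a finite group which acts freely on this component and kills its first cohomology, but has fixed points elsewhere on the threefold. A crepant resolution of the quotient does not touch the component, and the fixed points keep the threefold simply connected.

Sections 1 and 2 contain the general tools. The examples follow in sections 3 to 7.

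## 1. Real structures

A real structure on a projective manifold $X$ is an antiholomorphic involution $\sigma$. Its fixed locus is denoted by $X(\mathbb R)$. The following fact is well known, compare [Br1].

**1.1 Lemma.** *Let $X$ be a real Calabi–Yau threefold. There are Kähler classes $\kappa$ with $\sigma^*\kappa=-\kappa$. For the Ricci-flat metric in any such class, $X(\mathbb R)$ is totally geodesic and special Lagrangian.*

*Proof.* If $\kappa_0$ is a Kähler class, then so is $\kappa_0-\sigma^*\kappa_0$. Let $\omega$ be the Ricci-flat form in $\kappa$ [Ya]. By uniqueness $\sigma^*\omega=-\omega$. Hence $\sigma$ is an isometry, and its fixed locus is totally geodesic and Lagrangian. We can scale the holomorphic three-form $\Omega$ so that $\sigma^*\Omega=\overline\Omega$. Then $\operatorname{Im}\Omega$ vanishes on $X(\mathbb R)$. □

With this normalization $\Omega$ restricts to a real volume form on $X(\mathbb R)$.

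Our explicit equations will usually define varieties with singularities at non-real points. We remove these as follows.

**1.2 Remark.** *Let $V$ be a finite-dimensional real affine space of equations. If one member of its complexification defines a smooth variety, then a dense subset of $V$ does.*

Indeed, smoothness is a Zariski open condition for the projective families considered below. Suppose that the real locus of the initial equation is compact and cut out transversally. Then a small perturbation does not change its diffeomorphism type. If all equations are invariant under a finite group, the action on the real locus does not change either, by the equivariant form of Ehresmann's theorem.

Three of our constructions use double covers.

**1.3 Lemma.** *Let $Y$ be a real Fano threefold, or a simply connected real projective small resolution of a Fano threefold with ordinary double points. Let $s$ be a real section of $K_Y^{-2}$ whose divisor $B$ is smooth and misses the exceptional curves. Then the double cover $X=\{w^2=s\}$ in the total space of $K_Y^{-1}$ is a real Calabi–Yau threefold, and*
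$$X(\mathbb R)=\{(y,w);\ y\in Y(\mathbb R),\ w\in\Lambda^3T_yY(\mathbb R),\ w^2=s(y)\}.$$

*Proof.* The canonical bundle is trivial by the ramification formula, and the description of the real points is immediate.

Let $X_0\to Y_0$ be the double cover obtained by contracting the exceptional curves, if there are any. These contractions do not change the fundamental groups. Both varieties are local complete intersections and contain $B$ as an ample divisor. The Lefschetz theorem [GM, II.1.2] gives
$$\pi_1(X_0)\cong\pi_1(B)\cong\pi_1(Y_0).$$
The last group is trivial, by assumption or because Fano manifolds are simply connected. □

Thus $X(\mathbb R)$ is obtained from the orientation cover of the region $\{s\ge0\}$ by identifying the two points over each boundary point.

## 2. Finite quotients

We use three known results on a finite group $G$ of automorphisms of a Calabi–Yau threefold $X$.

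1. If $G$ preserves $\Omega$, then the closure $X'$ of the set of free orbits in the Hilbert scheme of $X$ is a projective crepant resolution of $X/G$. It is an isomorphism over the free orbits [BKR, Theorem 1.2].
2. A resolution of quotient singularities does not change the fundamental group [Ko1, Theorem 7.8].
3. The group $\pi_1(X/G)$ is the quotient of $G$ by the subgroup generated by the elements that have a fixed point [Ar].

**2.1 Proposition.** *Let $(X,\sigma)$ be a real Calabi–Yau threefold and $M$ a component of $X(\mathbb R)$. Let $G$ be a finite group of automorphisms that commute with $\sigma$. Assume:*

*a) $G$ preserves $M$ and its orientation, and acts freely on $M$.*

*b) $G$ is generated by elements that have a fixed point on $X$.*

*Then $M/G$ is a component of the real locus of a Calabi–Yau threefold.*

*Proof.* The group acts on $\Omega$ through a character. Since $\Omega|_M$ is a real volume form and the orientation is preserved, the values of this character are positive. Hence it is trivial.

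So $X'$ is smooth and projective with trivial canonical bundle. It is simply connected by b) and the second and third results above. The involution $\sigma$ permutes the free orbits and therefore induces a real structure on $X'$. By a), the closed connected three-manifold $M/G$ embeds in the three-manifold $X'(\mathbb R)$. Hence it is a component. □

The geometry passes from $M$ to $M/G$ by a theorem of Meeks and Scott [MS, Theorem 2.1]. It says that a smooth action of a finite group on a closed manifold of type $E^3$, $H^2\times\mathbb R$, Nil, $\widetilde{SL}_2$ or Sol preserves some structure of the same type.

By Poincaré duality, $M/G$ is a rational homology sphere if and only if $H^1(M,\mathbb Q)^G=0$. We will check this by means of the following observation.

**2.2 Remark.** *An orientation preserving involution with $2\gamma+2$ fixed points on a closed oriented surface of genus $\gamma$ acts as $-1$ on the first cohomology.*

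Indeed, the quotient is a sphere by the Hurwitz formula.

## 3. The variety of Mukai and Umemura

The zeros of the binary form
$$\varphi=xy(x^{10}+11x^5y^5-y^{10})$$
are the vertices of a regular icosahedron on the Riemann sphere. Let $Y\subset\mathbb P^{12}$ be the closure of the orbit of $[\varphi]$ under $PGL(2,\mathbb C)$. Mukai and Umemura [MU] proved that $Y$ is a smooth Fano threefold with $b_2=1$ and $K_Y^{-1}=\mathcal O(1)$. The orbit of $[\varphi]$ under $SO(3)$ is a known Lagrangian submanifold of $Y$, see [EL], [Sm].

**3.1 Proposition.** *A suitable double cover of $Y$ is a real Calabi–Yau threefold with Picard number one, and two components of its real locus are Poincaré spheres.*

*Proof.* The antipodal map of the Riemann sphere acts on the space $\mathbb P^{12}$ of divisors of degree 12 as a real structure. It normalizes $PGL(2,\mathbb C)$ and commutes with $SO(3)$. It fixes $[\varphi]$, because the icosahedron is centrally symmetric. So it preserves $Y$, and $Y(\mathbb R)$ contains the orbit
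$$SO(3)[\varphi]=SO(3)/A_5.$$
This is the Poincaré sphere. Being closed and of dimension three, it is a component of $Y(\mathbb R)$.

The sum of the squares of a real basis of $H^0(Y,K_Y^{-1})$ is positive on $Y(\mathbb R)$. By Bertini's theorem and 1.2, a nearby real section $s$ is still positive and has a smooth divisor $B$. For the corresponding double cover $X$, the real locus is the orientation cover of $Y(\mathbb R)$. It contains two copies of the Poincaré sphere.

The anti-invariant part of $H^2(X,\mathbb Q)$ under the covering involution is $H^2_c(Y-B,\mathcal L)$ for a local system $\mathcal L$ of rank one. It vanishes because $Y-B$ is smooth and affine of dimension three. Hence $b_2(X)=1$. □

This proves the Supplement and the case $S^3$ of the Theorem.

## 4. The product geometries

Let $Y$ be the product of the quadric $y_1^2+y_2^2+y_3^2=y_0^2$ and the conic $t_1^2+t_2^2=t_0^2$. Then $K_Y^{-1}=\mathcal O(2,1)$. We consider double covers $w^2=s(y,t)$ with $s$ of bidegree $(4,2)$. Setting $y_0=t_0=1$, we regard their real loci as hypersurfaces in $\mathbb R\times S^2\times S^1$.

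We define two commuting involutions by sign changes:
$$\begin{aligned}
g:&\quad (w;\,y_1,y_2,y_3;\,t_1,t_2)\longmapsto(-w;\,y_1,y_2,-y_3;\,-t_1,-t_2),\\
h:&\quad (w;\,y_1,y_2,y_3;\,t_1,t_2)\longmapsto(w;\,-y_1,-y_2,-y_3;\,t_1,-t_2).
\end{aligned}$$
The forms $s$ invariant under both include the squares of all monomials of bidegree $(2,1)$. So they have no base points, and 1.2 applies to them.

Both involutions preserve the orientation of $\mathbb R\times S^2\times S^1$ and the function $w^2-s$. Hence they preserve the induced orientation of the real locus.

The involution $g$ fixes the curve $\{y_3=0\}\times\{(0:1:i)\}$ of $Y$ pointwise, and $h$ fixes $\{y_0=0\}\times\{(1:1:0)\}$. These curves meet the ample branch divisor. Thus $g$ and $h$ have fixed points on the double cover.

**4.1 Proposition.** *For each of the geometries $S^2\times\mathbb R$, $E^3$ and $H^2\times\mathbb R$, some rational homology sphere of this type is a real component of a Calabi–Yau threefold.*

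*Proof.* In each case we give $s$ on $S^2\times S^1$. It is understood that $s$ is homogenized with $y_0,t_0$ and then perturbed as in 1.2.

First take $s=1$. The component $w=1$ is $S^2\times S^1$. On it $h$ acts freely and isometrically, and reverses the circle. We apply 2.1 to the group generated by $h$. The quotient is $\mathbb{RP}^3\#\mathbb{RP}^3$.

Now take, for small $\varepsilon>0$,
$$s=y_3^2+y_2^2-\varepsilon\qquad\text{or}\qquad s=y_3^2+y_1^2y_2^2-\varepsilon .$$
The set $\{s<0\}\subset S^2$ consists of two, respectively four, discs centered on the equator $y_3=0$. So the real locus is $M=\Sigma\times S^1$, where $\Sigma=\{w^2=s(y)\}$ has genus $\gamma=1$, respectively $\gamma=3$. Its geometry is $E^3$, respectively $H^2\times\mathbb R$.

The group $G=\langle g,h\rangle$ acts freely on $M$. Indeed, $g$ has no fixed point on $S^1$ and $h$ has none on $S^2$. A fixed point of $gh$ would have $w=0$ and $y=(0,0,\pm1)$, where $s$ is positive.

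On $\Sigma$ the fixed points of $g$ are given by $w=y_3=0$. Their number is $2\gamma+2$. So $g$ acts as $-1$ on $H^1(\Sigma,\mathbb Q)$, while $h$ acts as $-1$ on $H^1(S^1,\mathbb Q)$. Hence $H^1(M,\mathbb Q)^G=0$, and 2.1 finishes the proof. □

## 5. Some sextics

Consider the hypersurfaces
$$X:\qquad u^3+p(x)u+q(x)=0$$
in $\mathbb P(1,1,1,1,2)$, where $p,q$ are real forms of degrees 4 and 6 in $x_1,\dots,x_4$. They miss the singular point of the ambient space. The smooth ones are Calabi–Yau threefolds [Do]. Normalizing $|x|=1$, we regard $X(\mathbb R)$ as a hypersurface in $\mathbb{RP}^3\times\mathbb R$.

For real $x$ put $z_1=x_1+ix_2$ and $z_2=x_3+ix_4$. The real linear map
$$g:\quad(z_1,z_2,u)\longmapsto(iz_1,-iz_2,u)$$
defines an involution of $\mathbb P(1,1,1,1,2)$. It acts freely on $\mathbb{RP}^3\times\mathbb R$ and preserves the orientation.

We use only equations invariant under $g$. One of them is
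$$u^3+|z_1|^2\operatorname{Re}z_1^4+|z_2|^2\operatorname{Re}z_2^4=0.$$
It defines a smooth variety, since both binary sextics have distinct roots. So 1.2 applies.

The eigenspaces of $g$ on the complex space of the $x$ have dimension two. Together with $u=0$, each gives a line of fixed points, and this line meets $X$. Hence $g$ satisfies the assumptions of 2.1 whenever $X$ is smooth and $X(\mathbb R)$ is connected.

**5.1 Proposition.** *For each of the geometries* Nil *and $\widetilde{SL}_2$, some rational homology sphere of this type is a real component of a Calabi–Yau threefold.*

*Proof.* The quadratic forms
$$y_1+iy_2=2z_1\bar z_2,\qquad y_3=|z_1|^2-|z_2|^2$$
define the Hopf fibration $\mathbb{RP}^3\to S^2$, a circle bundle of Euler number $\pm2$. On the base, $g$ acts by $(y_1,y_2,y_3)\mapsto(-y_1,-y_2,y_3)$.

We take one of the following two invariant Morse functions $c$ on $S^2$. The table lists the values at all critical points.

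| $c$ | maxima | saddles | minima |
|---|---|---|---|
| $4y_1^2-2y_3-1$ | $13/4,\ 13/4$ | $1$ (south pole) | $-3$ (north pole) |
| $3(y_1^2-y_2^2)$ | $3,\ 3$ | $0,\ 0$ (the poles) | $-3,\ -3$ |

After homogenizing with $|x|^2$, the equation
$$u^3-3u=c(y)$$
is an invariant sextic of the above form. The same equation defines a closed oriented surface $\Sigma\subset S^2\times\mathbb R$. This surface is cut out transversally, because the critical values $\pm2$ of $u^3-3u$ are regular values of $c$. The real locus $M$ of the sextic is the pull-back of the Hopf bundle to $\Sigma$.

The set $\{c>2\}$ consists of two discs. The set $\{c<-2\}$ consists of $b$ discs, where $b=1$ in the first case and $b=2$ in the second. The three parts
$$u\ge1,\qquad |u|\le1,\qquad u\le-1$$
of $\Sigma$ project homeomorphically onto
$$\{c\ge-2\},\qquad\{|c|\le2\},\qquad\{c\le2\}.$$
They are connected and are glued along circles. So $\Sigma$ is connected, with Euler number $(2-b)+(-b)+0=2-2b$. Its genus is $b$.

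A point with $c>2$ has exactly one preimage in $\Sigma$. Hence $\Sigma\to S^2$ has degree $\pm1$, and $M$ is a circle bundle of Euler number $\pm2$ over a surface of genus $b$. Its geometry is Nil for $b=1$ and $\widetilde{SL}_2$ for $b=2$ [Sco, Theorem 5.3].

The Gysin sequence gives $H^1(M,\mathbb Q)=H^1(\Sigma,\mathbb Q)$. The fixed points of $g$ on $\Sigma$ are the points over the poles. By the table there are $3+1$, respectively $3+3$, of them. In both cases this is $2b+2$, so $g$ acts as $-1$ on $H^1(M,\mathbb Q)$. Now we apply 1.2 and 2.1. □

## 6. A fibre product

Let $f(y;t_0,t_1)$ be a real form of bidegree $(4,2)$ on $\mathbb P^1\times\mathbb P^1$, and put $t=t_1/t_0$. For general $f$ the double cover
$$S:\qquad u^2=f(y;t_0,t_1)$$
is a relatively minimal rational elliptic surface over the $t$-line. It has sections, namely the components of the singular fibres of the conic bundle $S\to\mathbb P^1_y$.

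We consider the fibre product
$$X:\qquad u^2=f(y;t_0,t_1),\qquad v^2=f(y';t_1,t_0).$$
For general $f$ the set of critical values of $t$ on $S$ is disjoint from its image under $t\mapsto1/t$. Indeed, this open condition can be achieved by a projective change of $t$. Then $X$ is one of the smooth threefolds with trivial canonical bundle studied by Schoen [Sch].

It is simply connected. Since $X\to\mathbb P^1$ has a section, $\pi_1(X)$ is a quotient of the fundamental group of a smooth fibre. That group is generated by the vanishing cycles of the two simply connected factors, and these are contractible in $X$.

We use a real structure and an involution that both exchange the factors:
$$\begin{aligned}
\sigma(u,y;\,v,y';\,t_0,t_1)&=(\bar v,\bar y';\,\bar u,\bar y;\,\bar t_1,\bar t_0),\\
g(u,y;\,v,y';\,t_0,t_1)&=(v,y';\,u,y;\,t_1,t_0).
\end{aligned}$$
They commute, and $g$ fixes the diagonal of the fibre $t=1$ pointwise.

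**6.1 Lemma.** *The first projection identifies $X(\mathbb R)$ with the part $M$ of the complex surface $S$ that lies over the circle $|t|=1$. Under this identification $g$ becomes the usual complex conjugation of $S$.*

*Proof.* On the base, $\sigma$ acts by $t\mapsto1/\bar t$. Over a point of the unit circle it exchanges the two factors of the fibre antiholomorphically. Its fixed locus there is the graph of a bijection between them. On $X(\mathbb R)$ we have $g=g\sigma$, and $g\sigma$ conjugates all coordinates. □

**6.2 Proposition.** *Some rational homology sphere of type* Sol *is a real component of a Calabi–Yau threefold.*

*Proof.* We take for $f$ a small general real perturbation of the form whose affine expression is
$$-(y^2+1)(y^2+\lambda(t)),\qquad \lambda(t)=t^2+t+\tfrac12 .$$
The curves
$$E_\lambda:\qquad u^2=-(y^2+1)(y^2+\lambda)$$
are smooth of genus one for $\lambda\in\mathbb C-\{0,1\}$. The polynomial $\lambda(t)$ does not take the values $0,1$ on the unit circle. So $M$ is a torus bundle over the circle, and its monodromy is that of the family $E_\lambda$ along the loop $\lambda(e^{i\theta})$.

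Let $A,B\in SL(2,\mathbb Z)$ be the monodromies around $0$ and $1$, chosen so that $AB$ belongs to a large circle. The fibres over $0$ and $1$ are nodal, so $\operatorname{tr}A=\operatorname{tr}B=2$.

The substitution $y=\sqrt\lambda\,\tilde y$, $u=\lambda\tilde u$ identifies $E_\lambda$ with $E_{1/\lambda}$. Along a large circle this identification changes by the involution $\tilde y\mapsto-\tilde y$. This involution has fixed points and hence acts as $-1$ on the first homology. So $-AB$ is unipotent, and $\operatorname{tr}AB=-2$.

We have
$$\operatorname{Im}\lambda(e^{i\theta})=\sin\theta\,(1+2\cos\theta).$$
So the loop crosses the real axis exactly at $\theta=0,\,2\pi/3,\,\pi,\,4\pi/3$, in the points $5/2,\,-1/2,\,1/2,\,-1/2$. Based at $-1/2$, it is the product of a positive loop around $0$ and a positive loop around both $0$ and $1$. Its monodromy therefore has trace
$$\operatorname{tr}(A^2B)=\operatorname{tr}A\cdot\operatorname{tr}AB-\operatorname{tr}B=-6 .$$
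Hence $M$ is a Sol manifold, and $H^1(M,\mathbb Q)$ is generated by the class of the base circle.

Complex conjugation preserves the orientation of the complex surface $S$ and the region $|t|\le1$. So it preserves the orientation of the boundary $M$. Its fixed points on $M$ would be real points of $S$ over $t=\pm1$. There are none, because the binary quartics $f(y;1,\pm1)$ are negative definite. Finally, conjugation reverses the base circle, so $H^1(M,\mathbb Q)^g=0$. Now 2.1 applies. □

## 7. A hyperbolic example

Hyperbolic manifolds can be glued from right-angled dodecahedra by the method of Löbell and Vesnin [Ve]. Real loci of toric varieties are glued from polytopes in the same way [DJ]. Smooth complete fans of icosahedral type exist [Su], but a smooth projective toric threefold never has a hyperbolic real locus [De]. We therefore realize only eleven faces of the dodecahedron by toric divisors. The twelfth comes from the branch locus of a double cover.

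Let $\Lambda\subset\mathbb Z^3$ be the lattice of vectors with even coordinate sum. Its twelve shortest vectors are the vertices of a cuboctahedron. We omit $a=(1,1,0)$ and denote the convex hull of the other eleven by $\Pi$. The thirteen facets of $\Pi$ are:

- four squares, in the planes $x=-1$, $y=-1$ and $z=\pm1$;
- one rectangle, in the plane $x+y=1$;
- two triangles, in the planes $x=1$ and $y=1$;
- six triangles, in the planes $\pm x\pm y\pm z=2$ other than $x+y\pm z=2$.

Any three vertices of a facet form a basis of $\Lambda$. So the fan over the faces of $\Pi$ defines a Gorenstein toric Fano threefold with five ordinary double points.

We assign the heights
$$(1,-1,0)\mapsto-1,\quad(-1,1,0)\mapsto1,\quad(1,0,1)\mapsto1,\quad(1,0,-1)\mapsto2,$$
and height $0$ to the other vertices. In each of the five parallelograms the two diagonals have different sums of heights. We draw the one with the smaller sum. This regular subdivision defines a projective small resolution $Y$. It is a smooth toric variety, hence simply connected, and it carries the standard real structure.

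Let $K$ be the triangulated union of the eleven facets of $\Pi$ other than those in $y=1$ and $x+y=1$.

**7.1 Lemma.** *The complex $K$ is isomorphic to the boundary of an icosahedron with the open star of one vertex removed.*

*Proof.* Let $\tau$ be the golden ratio. We send $(\pm1,\pm1,0)$ to $(\pm1,\pm\tau,0)$, and likewise for the cyclic permutations of the coordinates. This maps the vertices of the cuboctahedron to those of a regular icosahedron.

The edges of the icosahedron correspond to the edges of the cuboctahedron together with six diagonals. These are parallel to the $z$-axis in the squares $x=\pm1$, to the $x$-axis in the squares $y=\pm1$, and to the $y$-axis in the squares $z=\pm1$. In the four squares of $\Pi$ our heights select exactly these diagonals. The fifteen triangles of $K$ are then precisely the triangles that do not contain $a$. □

**7.2 Proposition.** *A suitable double cover of $Y$ is a Calabi–Yau threefold whose real locus is a closed hyperbolic manifold.*

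*Proof.* Each facet $F$ of $\Pi$ gives a monomial section $\chi_F$ of $K_Y^{-1}$. It is nonzero exactly on the torus orbits whose cones lie in the cone over $F$. These sections have no common zero. Put
$$\alpha=\sum_{F\subset K}\chi_F^2,\qquad\beta=\sum_F\chi_F^2.$$
Then $\rho=\alpha/\beta$ is a nonnegative real analytic function on $Y(\mathbb R)$. We first determine the open set $U=\{\rho>0\}$.

Let $P$ be a moment polytope of $Y$. It is dual to our triangulation of $\partial\Pi$. By [DJ],
$$Y(\mathbb R)=(P\times\Lambda/2\Lambda)/\sim ,$$
where $(p,e)\sim(p,e')$ if $e-e'$ lies in the span of the vectors belonging to the facets through $p$. Outside $K$ the triangulation has three triangles and two edges. Their duals form an arc $Z\subset\partial P$, and $U$ is the part of $Y(\mathbb R)$ over $P-Z$.

Let $D$ be the regular right-angled hyperbolic dodecahedron and $F_0$ one of its faces. Collapse $Z\subset P$ and $F_0\subset D$ to points. In each case we get a ball whose boundary is a regular cell complex. By 7.1, the cells other than the new vertex correspond in both cases to the simplices of $K$. Such a cell contains the new vertex exactly when its simplex lies in $\partial K$.

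The two complexes are therefore isomorphic. Coning cell by cell gives a homeomorphism $P-Z\cong D-F_0$ that respects faces. It follows that $U$ is homeomorphic to the interior of
$$W=(D\times\Lambda/2\Lambda)/\sim ,$$
where the eight copies of $F_0$ are left unglued. All dihedral angles of $D$ are right angles, and the vectors belonging to the glued faces at any vertex are independent modulo $2\Lambda$. Hence $W$ is a compact connected hyperbolic manifold with totally geodesic boundary.

Choose $\varepsilon>0$ so that $\rho$ has no critical value in $(0,\varepsilon]$. Then $N=\{\rho\ge\varepsilon\}$ is a compact manifold with boundary, and its interior is also homeomorphic to $U$. Compact three-manifolds with homeomorphic interiors are homeomorphic [Ed]. So $N\cong W$.

We now apply 1.3 to a small general real perturbation $s$ of $\alpha-\varepsilon\beta$. Since $K_Y^{-2}$ is globally generated and trivial on the exceptional curves, the divisor of $s$ is smooth and misses these curves. The region $\{s\ge0\}$ is diffeomorphic to $N$.

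So $X(\mathbb R)$ is homeomorphic to the orientation cover of $W$, with its boundary glued to itself by the covering involution. This involution is an isometry without fixed points, and the boundary is totally geodesic. The result is a closed hyperbolic manifold made of sixteen dodecahedra. In dimension three, homeomorphic manifolds are diffeomorphic. □

The boundary of $W$ consists of eight right-angled pentagons, so it has Euler number $-2$ and $W$ has Euler number $-1$. Since $W$ is the quotient of $X(\mathbb R)$ by an involution, we get $b_1(X(\mathbb R))\ge b_1(W)\ge2$. This example is therefore not a rational homology sphere.

The Theorem follows from 3.1, 4.1, 5.1, 6.2 and 7.2, together with 1.1.
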